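\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent{\bf Proof. }}{\hfill$\square$\medskip}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\def\DD{{\cal D}}
\def\FF{{\cal F}}
\def\TT{{\cal T}}
\def\WW{{\cal W}}
\def\cB{\overline{B}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{center}
{\Large\bf Unique Continuation\\[6pt]for $p$-Harmonic Functions\\[6pt]
on the Sierpi\'nski Carpet}\\[14mm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For every $1<p<\infty$, it is shown that a nonconstant $p$-harmonic
function on a connected open subset of the Sierpi\'nski carpet cannot
be constant on an open set, and cannot be flat to infinite order at a
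point. Its oscillation and its energy measure are locally doubling,
and its level sets have measure zero.

The proof needs from the equation only a growth lemma. It counts the
components of a superlevel set in two ways. Both counts involve the
same combinatorial function of the carpet, which therefore never has
to be computed.
\end{abstract}

\section{Introduction}

A harmonic function that is constant on a small disc is constant
everywhere, and since the work of Carleman \cite{Ca} we know that this
does not depend on analyticity. In the plane it remains true for
uniformly elliptic linear equations with measurable coefficients
\cite{BN,AM}, and for the $p$-Laplace equation \cite{Ma}, also with a
Lipschitz weight \cite{GK}. These proofs turn the solution, or its
gradient, into a quasiregular map. Here we ask what happens when the
equation is nonlinear and the space itself is rough.

On fractals with local cut points, unique continuation may fail. A
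harmonic function on the Vicsek set is constant on every dead end, and
many finitely ramified fractals carry localized eigenfunctions
\cite{BaK}. The Sierpi\'nski carpet is the basic fractal without such
points. Its Brownian motion and its Dirichlet form were constructed by
Barlow and Bass \cite{BB} and by Kusuoka and Zhou \cite{KZ}. A
$p$-energy was constructed by Shimizu \cite{Sh} and Kigami \cite{Ki}
for $p$ above the conformal dimension, and by Murugan and Shimizu
\cite{MS} for all $1<p<\infty$.

Can a nonconstant $p$-harmonic function on the carpet be constant on an
open set? Equivalently, can its energy measure miss an open set? We
have not found an answer in the literature. (The recent preprint
\cite{Co} concerns conjugate functions at the single critical exponent
$p_c$. We do not know how much it gives in that case, and we do not use
it.) We show that the answer is no for every $p$, in a quantitative
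form. The main point is the range $p\ne2$, where solutions cannot be
added and there is no Green kernel to represent them.

The argument has a combinatorial half and a topological half.

In the combinatorial half, we study the number of cells needed to build
$m$ disjoint paths across the carpet. Up to a constant factor, this
number does not depend on which sets the paths have to join. We get this
by folding the carpet along its grid lines, a device used by Barlow and
Bass \cite{BB} and by Bourdon and Kleiner \cite{BoK}, together with
Menger's theorem.

In the topological half, we count changes of sign around a region where
the function is small. Such counts were used by Benjamini and Lov\'asz
\cite{BL}, and by Bou-Rabee, Cooperman and Ganguly \cite{BCG}, to
restrict the vanishing sets of harmonic forms and functions on embedded
graphs. For linear equations on surfaces, the number of sign changes is
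tied to the rate of growth in \cite{Na,NPS}. The fact that a solution
grows fast in a narrow domain is the growth lemma of Landis \cite{La}.
Our key step (Lemma \ref{MANY}) goes in the other direction: it obtains
many sign changes from fast growth, using the growth lemma alone.

We first fix the notation and recall the facts we need about the
energy. The results are stated in subsection \ref{RESULTS}, where we
also sketch the argument. Sections \ref{NETS}--\ref{PHARM} contain the
proofs, and the last section has some variants and questions.

\subsection{The carpet and its $p$-energy}

Let $K\subseteq[0,1]^2$ be the standard Sierpi\'nski carpet. A {\it
cell} is one of the closed solid squares of side $3^{-n}$ ($n\ge0$)
retained in its construction, and $\ell(Q)$ denotes the side of a cell
$Q$. A {\it power of $3$} may have negative exponent. Distances are
measured in the maximum norm, and
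\[
B(x,r)=\{y\in K:~|y-x|<r\},\qquad \cB(x,r)=\{y\in K:~|y-x|\le r\}.
\]
We use the following elementary facts.

\smallskip

(K1) The boundary of every cell $Q$ lies in $K$. The set $K\cap Q$ is a
scaled copy of $K$, and has all the symmetries of the square.

\smallskip

(K2) Any $x,y\in K$ are joined by a path in $K$ of diameter at most
$C_0|x-y|$, where $C_0\ge1$ is an absolute constant. So the components
of an open subset of $K$ are open and path connected.

\smallskip

(K3) Take a $2\times2$ block of triadic squares of side $s$, and a power
$r\le s$ of $3$. Any two cells of side $r$ in the block are joined by a
chain of such cells in which consecutive cells share a side.

\smallskip

Let $d=\ln8/\ln3$, and let $\mu$ be the self-similar measure on $K$, so
that $\mu(B(x,r))$ is comparable to $r^d$ for $r\le1$. Fix
$1<p<\infty$. Let $\DD$ be the space of continuous functions of finite
$p$-energy, and let $\Gamma_f$ be the energy measure of $f\in\DD$. This
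is a finite Borel measure on $K$ which plays the role of
$|\nabla f|^p\,dx$. We need only the following properties, taken from
Theorems 1.1, 1.2, 1.4 and 1.5 of \cite{MS}.

\begin{prop}[Murugan and Shimizu]\label{ENERGY}
{\rm(a)} $\DD$ is a dense linear subspace of $C(K)$. It contains the
constants and is closed under composition with Lipschitz functions
(hence under $\max$ and $\min$).

{\rm(b)} $\Gamma_{f+g}(X)^{1/p}\le\Gamma_f(X)^{1/p}+\Gamma_g(X)^{1/p}$
for every Borel set $X$, and $\Gamma_{\Psi(f)}=|\Psi'(f)|^p\Gamma_f$ for
$\Psi\in C^1(\R)$. If $f-g$ is constant on $X$, then
$\Gamma_f(X)=\Gamma_g(X)$.

{\rm(c)} There are constants $\beta\ge p$ and $A_0,C\ge1$ such that for
every ball $B=B(x,r)$ and every $f\in\DD$ with mean $f_B$ on $B$,
\begin{equation}\label{POINCARE}
\int_B|f-f_B|^p\,d\mu\le Cr^\beta\,\Gamma_f(B(x,A_0r)).
\end{equation}
Moreover, there is a {\rm cutoff} $\phi\in\DD$ for $B$: it satisfies
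$0\le\phi\le1$, equals $1$ on $B$, is supported in $B(x,3r)$, and has
$\Gamma_\phi(K)\le Cr^{d-\beta}$.
\end{prop}

(The inequality $\beta\ge p$ holds because $\beta/p$ is the critical
Besov exponent, and Lipschitz functions have exponent $1$.)

Let $\Omega$ be an open subset of $K$. A continuous function $u$ on
$\Omega$ is {\it $p$-harmonic} if for every open set $V$ with compact
closure in $\Omega$, there is an $f\in\DD$ equal to $u$ on $V$ such that
\[
\Gamma_f(V)\le\Gamma_{f+g}(V)\qquad
\mbox{for all $g\in\DD$ supported in $V$.}
\]
By part (b), the measure $\Gamma_u$ is well defined on $\Omega$, and
$au+b$ is $p$-harmonic for all $a,b\in\R$.

\subsection{Main result: doubling}\label{RESULTS}

\subsubsection{$p$-harmonic functions.}

Let $\osc(z,r)$ denote the oscillation of $u$ on $\cB(z,r)$.

\begin{theorem}\label{MAIN}
Let $1<p<\infty$, and let $u$ be a nonconstant $p$-harmonic function on
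a connected open subset $\Omega$ of the carpet. For every compact
$E\subseteq\Omega$ there are $C_E,r_E>0$, depending also on $u$, such
that for $z\in E$ and $0<r<r_E$,
\begin{equation}\label{OSC}
0<\osc(z,2r)\le C_E\osc(z,r)
\end{equation}
and
\begin{equation}\label{GAMMA}
C_E^{-1}r^{d-\beta}\osc(z,r)^p\le\Gamma_u(B(z,r))
\le C_E\,r^{d-\beta}\osc(z,r)^p.
\end{equation}
Furthermore, every level set of $u$ has $\mu$-measure zero.
\end{theorem}

Iterating (\ref{OSC}) shows that $\osc(z,r)\ge r^N$ for some $N$ and all
small $r$. This is the strong unique continuation property. By
(\ref{OSC}) and (\ref{GAMMA}), the measure $\Gamma_u$ has full support
in $\Omega$ and is locally doubling.

\subsubsection{The growth property.}

Let $u$ be any continuous function on $\Omega$. We call the functions
$\pm(u-t)$, $t\in\R$, the {\it shifts} of $u$. A ball $B(x,r)$ is {\it
admissible} if $r<1/2$ and $\cB(x,r)\subseteq\Omega$. We say that $u$
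has the {\it growth property} with constant $A\ge2$ if the following
holds for every shift $v$.

\smallskip

(G) Suppose that $v(x)>0$, that $v\le0$ somewhere in $\cB(x,r)$, and
that $B(x,Ar)$ is admissible. Then there is a path in
$B(x,Ar)\cap\{v>0\}$ from $x$ to a point where $v\ge2v(x)$.

\smallskip

We will see that $p$-harmonic functions have this property, and derive
Theorem \ref{MAIN} from the next theorem. Here, and in Sections
\ref{NETS} and \ref{COUNT}, $K$ may also be the full unit square, with
all triadic squares as cells.

\begin{theorem}\label{GROWTH}
Let $u$ be a nonconstant function with the growth property on a
connected open set $\Omega\subseteq K$. For every compact
$E\subseteq\Omega$ there are $C_E,r_E>0$ such that for $z\in E$,
$0<r<r_E$ and $a\in\R$,
\[
0<\max_{\cB(z,2r)}|u-a|\le C_E\max_{\cB(z,r)}|u-a|.
\]
\end{theorem}

The idea is as follows. Suppose that $u$ is $2^\kappa$ times larger on
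some ball than on the concentric ball of one third the radius. Run $m$
disjoint corridors from the region where $u$ is small to the region
where it is large. If we measure the length of a corridor in units of
its local width, we can do this with total length about $\tau(m)$, for a
function $\tau$ defined below. Choose $m$ so that $\tau(m)/m$ is a small
multiple of $\kappa$. Then at some level $t$, in half of the corridors,
$|u|$ climbs from $t/2$ to $t$ within a short step. From such a step,
(G) lets us go on to positive or to negative values, as we please,
without leaving the corridor. Choosing the signs alternately, we find
about $m$ different components of $\{u>t\}$.

All these components must cross the next $k$ annuli. This requires
total length about $k\tau(m)$, and $u-t$ grows exponentially along the
way. So $\kappa$ is at most a constant times the average growth exponent
of $u$ over those annuli.

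We write $\log$ for the logarithm to base $2$. Positive constants $c,C$
may change from line to line. They are absolute in Section \ref{NETS},
depend only on $A$ in Section \ref{COUNT}, and depend only on the
constants of Proposition \ref{ENERGY} and on $p$ in Section \ref{PHARM}.
Constants with subscript $E$ may depend on $u$ and $E$ as well.

\section{Properties of nets}\label{NETS}

\subsection{The cost of disjoint crossings}

Let $s\le1$ be a power of $3$. A {\it forest of scale $s$} is a finite
nonempty family $\FF$ of cells of side at most $s$ with the following
property: if $Q\in\FF$, then every cell of side at most $s$ containing
$Q$ is in $\FF$. Its cells of side $s$ are its {\it roots}. The {\it
net} $N(\FF)\subseteq K$ is the union of the boundaries of its cells. It
is a plane graph of maximum degree at most $4$, whose vertices are the
corners of the cells of $\FF$. Every edge lies in a side of a cell of
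$\FF$.

Let $\tau(m)$ be the least number of cells in a forest of scale $1$
whose net contains $m$ disjoint paths from the left side of the unit
square to the right side. Clearly $\tau$ is nondecreasing, and
$\tau(1)=1$.

\begin{lemma}\label{TAU}
We have $\tau(2m)\le7\tau(m)$, and $\tau(m)/m\to\infty$. In particular,
$\tau(m)$ is finite and at least $cm$.
\end{lemma}

\begin{proof}
Copy an optimal forest for $m$ into the six cells of side $1/3$ in the
top and bottom rows, so that neighboring copies are mirror images. Each
of the two rows then has $m$ disjoint crossings, whence
$\tau(2m)\le1+6\tau(m)$.

Now take an optimal forest and fix $n$. Almost every vertical line
through the square meets horizontal edges of the net in at least $m$
points. At most $3^n+1$ of these lie on the grid of mesh $3^{-n}$. The
others lie on sides of cells smaller than $3^{-n}$. Integrating over the
lines gives $m-3^n-1\le2\cdot3^{-n}\tau(m)$. So
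$\liminf\tau(m)/m\ge3^n/2$ for every $n$.
\end{proof}

The local mesh size of the net of a forest $\FF$ of scale $s$ is
measured by
\[
\lambda(x)=\min_{Q\in\FF}\big(\ell(Q)+\dist(x,Q)\big).
\]
This function is positive and $1$-Lipschitz, and $\lambda\le s$ on
$N(\FF)$.

\begin{lemma}\label{SPACING}
{\rm(a)} If $x$ and $x'$ lie on disjoint edges of $N(\FF)$, then
$|x-x'|\ge\lambda(x)/2$.

{\rm(b)} The integral of $1/\lambda$ over $N(\FF)$, with respect to
length, is at most $C|\FF|$.
\end{lemma}

\begin{proof}
Let $x\in N(\FF)$, and let $S$ be the open square with center $x$ and
side $\lambda(x)$. Let $h$ be the least side of a cell of $\FF$ meeting
$S$; then $h>\lambda(x)/2$. Inside $S$, the net is contained in the grid
of mesh $h$, and its vertices are grid points.

(a) Suppose that $x'\in S$. Choose segments of this grid through $x$ and
$x'$ whose parts in $S$ lie on the two given edges. Since $|x-x'|<h$,
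the segments coincide or share an endpoint. In both cases they have a
common point $w$ with $|w-x|\le|x'-x|$. Then $w\in S$, so $w$ lies on
both edges, a contradiction.

(b) Take a cell at which the minimum $\lambda(x)$ is attained, and let
$Q\in\FF$ be the smallest cell containing it with
$\ell(Q)\ge\lambda(x)$. Then
\[
\lambda(x)>\ell(Q)/3\qquad\mbox{and}\qquad\dist(x,Q)\le\ell(Q).
\]
For a fixed $Q$, the points $x$ of the net with these two properties lie
on the grid of mesh $\ell(Q)/3$, in a square of side $3\ell(Q)$. So they
contribute at most $C$ to the integral.
\end{proof}

\subsection{Folding and unfolding}

The next two lemmas say that about $\tau(m)$ cells are necessary for any
$m$ long disjoint paths, and sufficient for about $m$ disjoint paths
with prescribed targets. Both use the {\it folding map}
\[
\pi_s(x_1,x_2)=s^{-1}\big(\dist(x_1,2s\Z),\ \dist(x_2,2s\Z)\big).
\]
It is continuous, and it maps each cell $Q$ of side $s$ onto the unit
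square by a similarity. By (K1), the cells in $Q$ are mapped bijectively
onto the set of all cells. By the {\it transpose} of a set we mean its
reflection in the diagonal $x_1=x_2$.

\begin{lemma}\label{FOLD}
Let $\FF$ be a forest of scale $s$ with at most $400$ roots. If $N(\FF)$
contains $q\ge1$ disjoint paths of diameter at least $2s$, then
$\tau(q)\le C|\FF|$.
\end{lemma}

\begin{proof}
The images of the cells of $\FF$ under $\pi_s$, and their transposes,
form a forest $\TT$ of scale $1$ with $|\TT|\le2|\FF|$. Let $m$ be the
largest number of disjoint left-right crossings in $N(\TT)$; thus
$\tau(m)\le2|\FF|$. By Menger's theorem, some set of $m$ vertices meets
all left-right crossings. Adding its transpose, we get a set $X$ of at
most $2m$ vertices meeting every connected subgraph that joins two
opposite sides.

On each of the $q$ paths, one of the coordinates takes two consecutive
values of $s\Z$. So its image under $\pi_s$ is a connected subgraph
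joining two opposite sides, and the path meets $\pi_s^{-1}(X)$. This set
has at most $800m$ points in the roots. Hence $q\le800m$, and Lemma
\ref{TAU} gives $\tau(q)\le C\tau(m)$.
\end{proof}

\begin{lemma}\label{UNFOLD}
Let $Q$ be a cell of side $r\le1/27$, let $z\in K\cap Q$, and let
$\gamma$ be a path in $\cB(z,11r)$ of diameter at least $2r$. For every
$m$ there is a forest of scale $r$ with at most $C\tau(m)$ cells, whose
net lies in $\cB(z,54r)$ and contains $\lceil m/9\rceil$ disjoint
connected subgraphs, each meeting both $\partial Q$ and $\gamma$.
\end{lemma}

\begin{proof}
Take a $2\times2$ block of triadic squares of side $27r$ whose interior
contains all points within distance $11r$ of $z$. Let $\WW$ be the set
of cells of side $r$ in the block. Take an optimal forest for $m$, add
its transpose, and pull the result back by $\pi_r$ into every cell of
$\WW$. This is our forest.

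A {\it row} is the union of a maximal horizontal string of adjacent
cells of $\WW$; {\it columns} are defined similarly. In each row, the
preimages of the $m$ left-right crossings are $m$ disjoint connected
subgraphs, each of which crosses every cell of the row from left to
right. The analogous statement holds for columns.

Let $X$ be any set of fewer than $m$ vertices. In every row and column,
choose one of these subgraphs avoiding $X$, and let $\Sigma$ be their
union. In each cell of $\WW$, the horizontal crossing meets the vertical
one. So $\Sigma$ is connected by (K3), and it has a vertex on
$\partial Q$.

We claim that $\Sigma$ meets $\gamma$. Since $\gamma$ has diameter at
least $2r$, some subpath of it joins two consecutive lines of the grid
of mesh $r$, say horizontal ones, and otherwise runs strictly between
them. The rows in this strip are disjoint closed rectangles. So the
subpath lies in one of them and joins its top to its bottom, and hence
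it meets the subgraph chosen in that row.

Let $Y$ be the set of endpoints of edges meeting $\gamma$. We have shown
that $X$ cannot separate the vertices on $\partial Q$ from $Y$. By
Menger's theorem, there are $m$ disjoint paths between these two sets.
Add to each path an edge at its end that meets $\gamma$. This adds at
most one vertex, which belongs to at most four of the other enlarged
paths. So at most $4m$ pairs of enlarged paths intersect, and by
Tur\'an's theorem at least $m/9$ of them are pairwise disjoint.
\end{proof}

\section{Proof of Theorem \ref{GROWTH}}\label{COUNT}

\subsection{Two lemmas about paths}

Let $u$ have the growth property, and put $D=A+1$. Applying (G)
successively with the radii $r,Dr,\dots,D^{j-1}r$, each time from the
endpoint of the previous path, we get:

\smallskip

(G$_j$) Suppose that $v(x)>0$, that $v\le0$ somewhere in $\cB(x,r)$, and
that $B(x,D^jr)$ is admissible. Then there is a path in
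$B(x,D^jr)\cap\{v>0\}$ from $x$ to a point where $v\ge2^jv(x)$.

\smallskip

The first lemma is the maximum principle.

\begin{lemma}\label{ESCAPE}
Let $B(z,R)$ be admissible, and let $v$ be a shift of $u$. Every
$x\in B(z,R)$ with $v(x)>0$ is joined by a path in
$\cB(z,R)\cap\{v>0\}$ to a point at distance $R$ from $z$.
\end{lemma}

\begin{proof}
Otherwise the component $U$ of $\{v>0\}$ containing $x$ lies in
$B(z,R)$. Since $v=0$ on its boundary, $v$ attains its maximum over $U$
on a compact subset of $U$. This subset is not open, because $K$ is
connected and $U\ne K$. So some maximum point $x_0$ is a limit of points
$y\in U$ with $v(y)<v(x_0)$. For such a $y$ close to $x_0$, apply (G) to
$v-v(y)$ at $x_0$. We get a point of $U$ where $v>v(x_0)$, a
contradiction.
\end{proof}

The second lemma gives an escape route that keeps away from the zero set
and has few steps.

\begin{lemma}\label{CHAIN}
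Let $B(z,R)$ be admissible, and put $R'=D^{-6}R$. Let $v$ be a shift of
$u$ with $v(z)\le0$, and let $S$ be its maximum on $\cB(z,R)$. Let
$\rho(x)$ be the distance of $x$ from $\cB(z,R)\cap\{v\le0\}$. Suppose
that $x_0\in B(z,R')$ and $v(x_0)>0$. Then there are points
$x_1,\dots,x_L$, of which exactly the last lies outside $B(z,R')$, and
paths $\gamma_i$ in $\{v>0\}$ from $x_i$ to $x_{i+1}$, such that for
$0\le i<L$, with $\rho_i=\rho(x_i)$,
\begin{equation}\label{STEP}
\gamma_i\subseteq B(x_i,D^5\rho_i),\qquad
\rho\ge D^{-4}\rho_i\ \mbox{ on }\gamma_i,
\end{equation}
and
\begin{equation}\label{LENGTH}
L-i\le C+\log\frac{S}{v(x_i)}.
\end{equation}
\end{lemma}

Note that $\rho(x)\le|x-z|$. So by (\ref{STEP}), all these paths lie in
$B(z,2R/3)$.

\medskip

\begin{proof}
Define $\alpha$ by $D^\alpha=\sqrt2$, and put $F=v/\rho^\alpha$. Let
$x\in B(z,R')$ and $v(x)>0$. Apply (G$_5$) to $v-v(x)/2$ with
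$r=\rho(x)$. We get a path in $B(x,D^5\rho(x))$ on which $v>v(x)/2$. At
its endpoint, $v\ge16v(x)$ and $\rho\le D^6\rho(x)$, so $F\ge2F(x)$
there. Stop the path at the first point where $F=2F(x)$. Up to this
point,
\[
\rho^\alpha=v/F\ge\rho(x)^\alpha/4=(D^{-4}\rho(x))^\alpha.
\]
Starting from $x_0$, we repeat this step as long as the current point
lies in $B(z,R')$. This gives (\ref{STEP}), and $F(x_{i+1})=2F(x_i)$.

For $x$ as above, let $j$ be the largest integer with
$D^j\rho(x)\le R/2$. By (G$_j$), $v(x)\le2^{-j}S\le D^{-j\alpha}S$.
Hence
\[
v(x)R^{-\alpha}\le F(x)\le S\,(D^j\rho(x))^{-\alpha}\le CSR^{-\alpha}.
\]
So the process stops, and comparing $F(x_i)$ with $F(x_{L-1})$ gives
(\ref{LENGTH}).
\end{proof}

\subsection{Setup for the proof}

In the next two subsections, $B(z,R)$ is an admissible ball, $r$ is a
power of $3$ with $100r\le R$, and
\[
M(s)=\max_{\cB(z,s)}|u|.
\]
For $t>0$, let $q(t)$ be the number of components of
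$B(z,R)\cap\{u>t\}$ that contain a point of $B(z,60r)$ where $u\ge2t$.
It is finite by uniform continuity and (K2). We estimate $q(t)$ from
both sides.

\subsection{Bounding the number of components from below}

\begin{lemma}\label{MANY}
There is a constant $c_1>0$ with the following property. Let $\kappa$
and $m$ be positive integers such that
\[
M(3r)<2^{-\kappa}M(9r)\qquad\mbox{and}\qquad\tau(m)\le c_1\kappa m.
\]
Then $q(t)\ge m/36-1$ for some $t\ge2^{-\kappa}M(9r)$.
\end{lemma}

\begin{proof}
Put $\delta=M(9r)$, and call $\delta/2,\delta/4,\dots,2^{-\kappa}\delta$
the {\it levels}. On $\cB(z,3r)$, the function $|u|$ is below every
level. Let $Q$ be a cell of side $r$ containing $z$. By Lemma
\ref{ESCAPE}, there is a path $\gamma$ in $\cB(z,11r)$ of diameter at
least $2r$ on which $|u|>\delta/2$.

Apply Lemma \ref{UNFOLD}, and let $\lambda\le r$ be the mesh size
function on the net it provides. In each of the $n=\lceil m/9\rceil$
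subgraphs, choose an arc $\sigma_j$ that starts at a point
$a_j\in\partial Q$, does not meet $Q$ again, and ends on $\gamma$. Put
$\eta=1/(10D^3)$. Cut each arc into consecutive pieces, so that the
piece starting at a point $y'$ has length $\eta\lambda(y')$; the last
piece may be shorter. The integral of $1/\lambda$ over a full piece is
at least $\eta/2$. By Lemma \ref{SPACING}(b), the total number of pieces
is at most $n+C\tau(m)\le C\tau(m)$.

For an arc $\sigma_j$ and a level $t$, let $y$ be the first point of the
arc with $|u(y)|=t$, and let $y'$ be the last starting point of a piece
before $y$. We call the pair $(j,t)$ {\it good} if $|u(y')|\le t/2$. For
a bad pair we have $|u(y')|<t<2|u(y')|$, so each piece accounts for at
most one bad pair. If $c_1$ is small, at most half of the $n\kappa$
pairs are bad. We can therefore fix a level $t$ that is good for at
least $n/2$ arcs.

\medskip

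\noindent{\bf Claim.} {\it For each of these arcs, there are two paths
$P_j^+$ and $P_j^-$ in $B(z,60r)$, which start at $a_j$ and do not meet
$Q$ again, such that

--- $u>-t$ on $P_j^+$, and $u\ge3t$ at its end;

--- $u<t$ on $P_j^-$, and $u\le-3t$ at its end.

\noindent Paths with different indices $j$ are disjoint.}

\medskip

Label the points $y,y'$ as $y^+,y^-$ so that $u(y^+)>u(y^-)$. These two
values lie in $[-t,t]$ and differ by at least $t/2$. The part of
$\sigma_j$ up to $y^+$ lies in $\{u>-t\}$. Continue it by applying
(G$_3$) to $u-u(y^-)$ at $y^+$, with radius $\eta\lambda(y')$. On the
continuation $u>u(y^-)\ge-t$, and at its end $u\ge u(y^-)+4t\ge3t$. This
gives $P_j^+$. Symmetrically, $P_j^-$ follows $\sigma_j$ up to $y^-$,
and is continued by applying (G$_3$) to $u(y^+)-u$.

Both continuations stay within distance $\lambda(y')/5$ of $y'$. By
Lemma \ref{SPACING}(a), they avoid the other arcs and their
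continuations. They lie in $B(z,55r)$, and they avoid $Q$ because
$|y-z|>3r$. This proves the Claim.

\medskip

Discard one good arc if their number is odd, and number the rest
$1,\dots,2q$ in the cyclic order of the points $a_j$ on $\partial Q$.
Then $q\ge m/36-1$. We show that the ends of the paths $P_j^+$ with odd
$j$ lie in different components of $B(z,R)\cap\{u>t\}$.

Suppose that the ends of $P_i^+$ and $P_j^+$ ($i<j$, both odd) are
joined in this set. We get a path $P$ from $a_i$ to $a_j$ in
$B(z,R)\cap\{u>-t\}$ that is disjoint from $P_{i+1}^-$ and $P_{j+1}^-$.
By Lemma \ref{ESCAPE}, the last two paths can be continued inside
$\{u<-t\}$ to the curve $\{x\in\R^2:~|x-z|=R\}$. Join them along this
curve. We get a path $P'$ in the plane from $a_{i+1}$ to $a_{j+1}$,
disjoint from $P$. Since $|u|<t$ on $K\cap Q$, neither $P$ nor $P'$
enters the interior of $Q$. But their endpoints alternate on
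$\partial Q$, which contradicts the Jordan curve theorem.
\end{proof}

\subsection{Bounding the number of components from above}

\begin{lemma}\label{FEW}
There is a constant $k_0$ such that if $k\ge k_0$, $3^kr\le R$,
$t>|u(z)|$ and $1\le q\le q(t)$, then
\[
\tau(q)\le C+\frac{Cq}{k}\log\frac{M(R)}{t}.
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{CHAIN} with $v=u-t$, and take $k_0$ so large that
$R'\ge120r$. Fix $q$ of the components counted by $q(t)$, and let $U$ be
one of them. Start the chain at a point $x_0\in U\cap B(z,60r)$ with
$v(x_0)\ge t$. Since $M(R)\ge2t$, (\ref{LENGTH}) gives
\begin{equation}\label{LBOUND}
L\le C\log(M(R)/t).
\end{equation}

Let $h_i$ be the largest power of $3$ not exceeding
$\rho_i/(4C_0D^4)$. For every $i<L$, {\it mark} all cells of side $h_i$
meeting $\gamma_i$. By (\ref{STEP}) and (K2), each marked cell $Q$
satisfies $K\cap Q\subseteq U$, and $3\ell(Q)\le\rho(y)\le|y-z|$ for all
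$y\in Q$. The maximal marked cells have disjoint interiors and a
connected union. So the union $H_U$ of their boundaries is a connected
subset of $U$. It contains a point within distance $90r$ of $z$, and a
point at distance at least $R'/2$ from $z$.

\medskip

\noindent{\bf Claim.} {\it At most $CL$ cells of side at most $R$
contain a marked cell.}

\medskip

Fix a side length $\ell\le R$, and split the set
$I_\ell=\{i:~h_i\le\ell\}$ into maximal runs of consecutive indices. A
cell of side $\ell$ containing a marked cell is within distance $C\ell$
of some $x_i$ with $i\in I_\ell$. Since $|x_{i+1}-x_i|\le Ch_i$, a run
accounts for at most $C(1+\sum h_i/\ell)$ such cells, where the sum is
over the run. Summed over all $\ell$ and all runs, the terms $h_i/\ell$
give at most $3L/2$.

It remains to count the runs. By (\ref{STEP}), consecutive numbers
$h_i$ have bounded ratio. So a run other than $\{0,\dots,L-1\}$ has an
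end $i$ with $c\ell\le h_i\le\ell$, and there are at most $CL$ such runs
in all. The whole set is a run only if $\ell\ge\max h_i$. As
$|x_L-x_0|\ge R'/2$, we have $\max h_i\ge cR/L$, and so this happens for
at most $C+\log L$ values of $\ell$. This proves the Claim.

\medskip

Let $\FF$ be the family of all cells counted in the Claim, for all $q$
components. By (\ref{LBOUND}), $|\FF|\le Cq\log(M(R)/t)$. Let $s$ range
over the powers of $9$ with $30r\le s\le R'/16$. If $k_0$ is large,
their number $J$ is at least $k/3$. Let $\FF_s$ consist of the cells of
side $s$ meeting the annulus $\{3s\le|x-z|\le8s\}$, together with the
cells of $\FF$ contained in them. This is a forest of scale $s$ with at
most $400$ roots. Its cells lie in $\{2s\le|x-z|\le9s\}$, so these
forests are disjoint, and
\[
\sum_s|\FF_s|\le400J+|\FF|.
\]

Each $H_U$ contains an arc that lies in the annulus and crosses it. This
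arc lies in $N(\FF_s)$, since a boundary point of a cell larger than $s$
is also a boundary point of a cell of side $s$. Deleting the incomplete
edges at its two ends leaves a path of diameter at least $3s$. These $q$
paths are disjoint, so $\tau(q)\le C|\FF_s|$ by Lemma \ref{FOLD}.
Averaging over $s$ gives the assertion.
\end{proof}

\subsection{Completing the proof}

We first combine the two bounds into a three-ball inequality.

\medskip

\noindent{\bf Claim 1.} {\it There is a constant $k_1$ such that if
$k\ge k_1$, $3^kr\le R$ and $M(9r)>0$, then $M(3r)>0$ and}
\begin{equation}\label{THREE}
\log\frac{M(9r)}{M(3r)}\le C+\frac Ck\log\frac{M(R)}{M(9r)}.
\end{equation}

\smallskip

It suffices to bound, by the right hand side, every integer $\kappa$
with $M(3r)<2^{-\kappa}M(9r)$. We may assume that $\kappa$ exceeds a
large constant. By Lemma \ref{TAU}, there is then a largest $m$ with
$\tau(m)\le c_1\kappa m$, and $m\ge144$. Take $t$ from Lemma \ref{MANY},
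and put $q=\lceil m/72\rceil$. Then $q\le q(t)$ and $t>|u(z)|$. By Lemma
\ref{TAU} and the maximality of $m$,
$\tau(q)\ge c\,\tau(2m)\ge c\kappa m$. So Lemma \ref{FEW} gives
\[
c\kappa m\le C+\frac{Cm}{k}\left(\kappa+\log\frac{M(R)}{M(9r)}\right).
\]
If $k_1$ is large, the term with $\kappa$ on the right can be absorbed
on the left, and Claim 1 follows. Of course, it applies to $u-a$ for
every constant $a$.

\medskip

\noindent{\bf Claim 2.} {\it $u$ is not constant on any nonempty open
set.}

\smallskip

Let $Z$ be the interior of $\{u=a\}$, and let $x\in\Omega$ be a limit
point of $Z$. Choose $R$ so that $B(z,R)$ is admissible for all $z$ near
$x$. For such a $z\in Z$, the function $u-a$ vanishes on a small ball
about $z$. By repeated use of Claim 1, it vanishes on $B(z,3^{-k_1}R)$.
Taking $z$ close to $x$, we get $x\in Z$. So $Z$ is open and closed in
$\Omega$, and since $u$ is nonconstant, $Z$ is empty.

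\medskip

Now fix the compact set $E$, and a power $R$ of $3$ such that $B(z,2R)$
is admissible for all $z\in E$. Let $E'=\{x\in K:~\dist(x,E)\le R\}$,
and let $\omega(x,s)$ be the maximum of $|u-u(x)|$ on $\cB(x,s)$.

\medskip

\noindent{\bf Claim 3.} {\it There is a constant $b\ge1$ such that
$\log(1/\omega(x,s))\le C_E(\log(1/s))^b$ for $x\in E'$ and $0<s\le R$.}

\smallskip

Put $w_k=\log\big(\omega(x,R)/\omega(x,3^{1-k}R)\big)$. By Claim 2 and
compactness, $\omega(x,s)$ is bounded away from $0$ on $E'$ for each
fixed $s$. So $w_{k_1-1}\le C_E$. For $k\ge k_1$, inequality
(\ref{THREE}) for $u-u(x)$ reads
\[
w_k\le(1+C/k)\,w_{k-1}+C.
\]
Hence $w_k\le C_Ek^{C+1}$, which proves the Claim.

\medskip

\noindent{\bf Claim 4.} {\it There is a number $q_E$ such that for every
$z\in E$ and every shift $v$ with $v(z)\le0$, at most $q_E$ components
of $B(z,R)\cap\{v>0\}$ meet $B(z,R'/2)$.}

\smallskip

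Let $U$ be such a component, and start the chain of Lemma \ref{CHAIN} at
a point of $U\cap B(z,R'/2)$. We first show that for $i<L$,
\begin{equation}\label{HARNACK}
\omega(x_i,\rho_i/A)\le v(x_i).
\end{equation}
Let $y\in\cB(x_i,\rho_i/A)$; then $v(y)>0$. If $v(y)>v(x_i)$, apply (G)
to $v(y)-v$ at $x_i$. We get a point of $B(x_i,\rho_i)$ where
$v\le2v(x_i)-v(y)$. Since $v$ is positive there, $v(y)<2v(x_i)$. This
proves (\ref{HARNACK}).

By (\ref{LENGTH}), (\ref{HARNACK}) and Claim 3, we have
$L-i\le C_E(\log(1/\rho_i))^b$. With $\rho^*=\max_{i<L}\rho_i$, it
follows that
\[
\frac{R'}2\le D^5\sum_{i<L}\rho_i
\le D^5\sum_{j=1}^\infty\min\left\{\rho^*,\ 2^{-(j/C_E)^{1/b}}\right\}.
\]
The right hand side tends to $0$ with $\rho^*$, so $\rho^*\ge c_E$. By
(K2), $U$ contains a ball of radius $c_E/(2C_0)$. The centers of these
balls, for different components, are at least this far apart. So their
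number is bounded, as claimed.

\medskip

To finish, put $m=36(q_E+2)$, and fix an integer $\kappa$ with
$\tau(m)\le c_1\kappa m$. Let $z\in E$ and $a\in\R$, let $r\le R'/120$
be a power of $3$, and define $M$ using $u-a$. If we had
$M(3r)<2^{-\kappa}M(9r)$, then Lemma \ref{MANY} would contradict Claim 4
for $v=u-a-t$. Hence $M(9r)\le2^\kappa M(3r)$. Using this for two
consecutive values of $r$ gives the doubling inequality for all small
radii, and the maxima are positive by Claim 2. This proves Theorem
\ref{GROWTH}.

\section{Proof of Theorem \ref{MAIN}}\label{PHARM}

From now on $K$ is the carpet. We have to verify (G) for $p$-harmonic
functions. The tools for this are standard: a capacity bound for a pair
of continua, and Moser's logarithmic estimate (see \cite{HKM}).
Estimates of this kind underlie the Harnack inequality in \cite{MS}.

\subsection{A lemma about capacity}

The following covering argument is due to Heinonen and Koskela
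\cite{HK}. Put $A_1=2+6A_0$.

\begin{lemma}\label{TWOPATHS}
Let $f\in\DD$ and $r<1$. Suppose that $\cB(x,2r)$ contains two paths of
diameter at least $r$, with $f\le0$ on one and $f\ge1$ on the other.
Then $\Gamma_f(B(x,A_1r))\ge cr^{d-\beta}$.
\end{lemma}

\begin{proof}
On one of the paths, say $\sigma$, the function $f$ differs by at least
$1/2$ from its mean on $B(x,3r)$. Let $y\in\sigma$ and
$s_j=6\cdot2^{-j}r$. Comparing the means of $f$ on the balls $B(y,s_j)$
by (\ref{POINCARE}), we get
\[
\frac12\le C\sum_{j=0}^\infty
\left(s_j^{\beta-d}\,\Gamma_f(B(y,A_0s_j))\right)^{1/p}.
\]
Since $\beta-d+1>0$, the series $\sum_j(s_j/r)^{(\beta-d+1)/p}$
converges. Hence for some $j$, depending on $y$,
\[
\Gamma_f(B(y,A_0s_j))\ge cr^{d-\beta-1}s_j.
\]
Among the balls obtained in this way, choose a disjoint family whose
fivefold enlargements cover $\sigma$. Since $\sigma$ is connected, the
sum of their radii is at least $r/10$. They lie in $B(x,A_1r)$, and
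adding the inequalities proves the lemma.
\end{proof}

\subsection{Verifying the growth property}

\begin{prop}\label{VERIFY}
Every $p$-harmonic function has the growth property, with a constant $A$
that does not depend on the function.
\end{prop}

\begin{proof}
By Proposition \ref{ENERGY}(a), for any two disjoint compact sets there
is a nonnegative function in $\DD$ equal to $0$ on one and to $1$ on the
other. Let $v$ be a shift of the given function.

First we check the conclusion of Lemma \ref{ESCAPE} directly. Suppose
that a component $U$ of $\{v>0\}$ lies in an admissible ball, and let
$0<a<\sup_Uv$. Let $g=(v-a)^+$ on $U$ and $g=0$ elsewhere. Then
$g\in\DD$: it equals $\min\{(f-a)^+,\chi\}$, where $f\in\DD$ agrees with
$v$ on $U$, and $\chi\ge0$ vanishes outside $U$ and is large on the
compact set $U\cap\{v\ge a\}$. Comparing $v$ with $v-g$ gives
$\Gamma_v(U\cap\{v>a\})=0$. So $\Gamma_g=0$, and $g$ is constant by
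(\ref{POINCARE}). This is a contradiction.

Next, suppose that $v(x)>0$, $v(y)\le0$ and $|x-y|\le r$, and that
$B=B(x,5A_1r)$ is admissible. Let $U$ be the component of
$B\cap\{v>0\}$ containing $x$, and let $S=\sup_Uv$. Assume that
$v(x)>(1-\eps)S$, where $0<\eps<1/4$. We are going to bound $\eps$ from
below.

Put $w=1+\eps-v/S$, so that $w\ge\eps$ on $U$ and $w(x)<2\eps$. There is
a function $W\in\DD$ with $\eps\le W\le1/2$ such that, on the ball
$B'=B(x,4A_1r)$,
\[
W=\min\{w,1/2\}\ \mbox{ in }U,\qquad W=1/2\ \mbox{ outside }U.
\]
Indeed, the set $\cB(x,4A_1r)\cap\{w\le1/2\}$ splits into two compact
parts, one in $U$ and one outside $U$. Take $\chi\in\DD$ equal to $0$ on
the first and to $1$ on the second, and take $f\in\DD$ equal to $w$ on
$B$. Then let $W$ be the truncation of $\max\{f,\chi\}$ to the range
$[\eps,1/2]$.

Let $G=B'\cap\{W<1/2\}$; on this set $W=w$. Let $\phi$ be a cutoff for
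$B(x,A_1r)$. For $\eta>0$ we use the perturbation
$W_\eta=(W^p+\eta\phi^p)^{1/p}$, as in the convexity argument of
\cite{DS}. The function $g=\min\{W_\eta,1/2\}-W$ is supported in $B'$
and vanishes on $B'\setminus G$. Since $w$ is $p$-harmonic,
\begin{equation}\label{MINIMAL}
\Gamma_W(G)=\Gamma_w(G)\le\Gamma_{w+g}(G)\le\Gamma_{W_\eta}(G).
\end{equation}
Put $\nu=\Gamma_W+\Gamma_\phi$ and $\psi=\phi/W$, and write
$\Gamma_W=\xi^p\nu$ and $\Gamma_\phi=\zeta^p\nu$. The triangle
inequality of Proposition \ref{ENERGY}(b) holds on every Borel set, so
it holds for the densities as well. Together with the chain rule, it
gives
\[
\Gamma_{W_\eta}(G)\le
\int_G(\xi+\eta\psi^{p-1}\zeta)^p\,(1+\eta\psi^p)^{1-p}\,d\nu.
\]
The functions $\xi,\zeta,\psi$ are bounded, and at $\eta=0$ the integral
equals $\Gamma_W(G)$. By (\ref{MINIMAL}), its right derivative at $0$ is
nonnegative:
\[
(p-1)\int_G(\psi\xi)^p\,d\nu\le p\int_G(\psi\xi)^{p-1}\zeta\,d\nu.
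\]
By H\"older's inequality, $\int_G(\psi\xi)^p\,d\nu\le C\Gamma_\phi(K)$.
Since $W$ is constant on $B'\setminus G$, we conclude that
\begin{equation}\label{LOG}
\Gamma_{\ln W}(B(x,A_1r))\le Cr^{d-\beta}.
\end{equation}

By the first part of the proof, there are paths in $\cB(x,2r)$ from $x$
and from $y$ to points at distance $2r$ from $x$, with $w<2\eps$ on the
first and $w>1/2$ on the second. The first path lies in $U$, so
$W<2\eps$ on it, while $W=1/2$ on the second. Lemma \ref{TWOPATHS} and
(\ref{LOG}) give $(\ln(1/(4\eps)))^p\le C$. This is the lower bound on
$\eps$.

Thus there is a constant $\theta>1$ such that $x$ is joined in
$B\cap\{v>0\}$ to a point where $v\ge\theta v(x)$. Repeat the argument
from this point, with $r$ replaced by $(5A_1+1)r$. After a bounded
number of steps the value of $v$ has doubled, and this proves (G).
\end{proof}

\subsection{Completing the proof}

Since $\osc(z,r)=2\min_a\max_{\cB(z,r)}|u-a|$, inequality (\ref{OSC})
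follows from Proposition \ref{VERIFY} and Theorem \ref{GROWTH}.

For the lower bound in (\ref{GAMMA}), start at points of $\cB(z,r)$
where $u$ is largest and smallest. By Lemma \ref{ESCAPE}, there are
paths from them to distance $2r$ from $z$ such that the values of $u$ on
the first exceed those on the second by at least $\osc(z,r)/3$. Lemma
\ref{TWOPATHS} gives
\[
\Gamma_u(B(z,A_1r))\ge cr^{d-\beta}\osc(z,r)^p.
\]
For the upper bound, put $h=\osc(z,4r)$, and add a constant to $u$ so
that $0\le u\le h$ on $B(z,4r)$. Let $\phi$ be a cutoff for $B(z,r)$, and
let $G=B(z,4r)\cap\{u>h(1-\phi)\}$. Comparing $u$ with
$\min\{u,h(1-\phi)\}$ on $B(z,4r)$ gives
$\Gamma_u(G)\le h^p\Gamma_\phi(K)$. Since $u=0$ on $B(z,r)\setminus G$,
\[
\Gamma_u(B(z,r))\le Cr^{d-\beta}\osc(z,4r)^p.
\]
These two bounds and (\ref{OSC}) imply (\ref{GAMMA}).

Finally, let $u(z)=a$. Take $C_E$ from Theorem \ref{GROWTH} for
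$E=\{z\}$, and fix $j$ with $2^j>C_E$. For small $r$, let $y$ maximize
$|u-a|$ on $\cB(z,r)$. If $u=a$ somewhere in $B(y,D^{-j}r)$, then
(G$_j$) gives a point of $B(z,2r)$ where $|u-a|\ge2^j|u(y)-a|$, contrary
to Theorem \ref{GROWTH}. So the level set $\{u=a\}$ misses a ball of
radius $D^{-j}r$ inside $B(z,2r)$, for every small $r$. Thus none of its
points is a density point, and it has $\mu$-measure zero. This proves
Theorem \ref{MAIN}.

\section{Concluding remarks}

\noindent{\bf 1.} We used the symmetries of the set $K$, but no symmetry
or self-similarity of the energy. Proposition \ref{ENERGY} remains true
if all the measures $\Gamma_f$ are multiplied by a fixed Borel function
bounded away from $0$ and $\infty$. So Theorem \ref{MAIN} also holds for
every such conductivity on the carpet.

\medskip

\noindent{\bf 2.} On the full square, Theorem \ref{GROWTH} applies to
degenerate equations in the plane. Let $a$ be a Muckenhoupt $A_p$
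weight, and let $u$ be a continuous weak solution of
${\rm div}\,{\cal A}(x,\nabla u)=0$ in the sense of \cite{HKM}, where
${\cal A}$ is only measurable in $x$ and
\[
{\cal A}(x,\xi)\cdot\xi\ge a(x)|\xi|^p,\qquad
|{\cal A}(x,\xi)|\le\Lambda\,a(x)|\xi|^{p-1}.
\]
The proof of Proposition \ref{VERIFY} needs three changes. The maximum
principle follows by testing the equation with $g$. Inequality
(\ref{LOG}) becomes
\[
\int_{B(x,2r)}|\nabla\ln W|^pa\le Cr^{-p}\int_{B(x,2r)}a,
\]
and follows by testing with $\phi^p(W^{1-p}-2^{p-1})$ for a Lipschitz
cutoff $\phi$. In place of Lemma \ref{TWOPATHS}, note that both paths
meet every curve $\{y:~|y-x|=s\}$ with $r<s<2r$. So
$\int_{B(x,2r)}|\nabla\ln W|\ge r\ln(1/(4\eps))$, and H\"older's
inequality and the $A_p$ condition bound $\eps$ from below. Hence these
solutions have the strong unique continuation property too.

\medskip

\noindent{\bf 3.} The following questions are not settled by our method.

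\begin{itemize}
\item Can two different $p$-harmonic functions on a connected open
subset of the carpet agree on an open set, when $p\ne2$? We do not know
the growth property for their difference.

\item Does Theorem \ref{MAIN} hold on the Menger sponge? Lemma
\ref{MANY} depends on the Jordan curve theorem.

\item Which planar fractals without reflection symmetries satisfy
Theorem \ref{GROWTH}? One would need substitutes for Lemmas \ref{TAU},
\ref{FOLD} and \ref{UNFOLD}; the combinatorial Loewner property of
\cite{BoK} is a natural hypothesis to try.
\end{itemize}

\end{document}
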